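\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}{Convention}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cS}{\mathcal S}
\newcommand{\low}{\mathrm{low}}
\newcommand{\van}{\mathrm{van}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
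\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ev}{ev}

\title[Gromov--Witten classes and conductor one]{Gromov--Witten classes and Galois representations of conductor one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Levine--Pandharipande conjecture predicts that Gromov--Witten classes are tautological, and hence of Hodge type $(p,p)$. We prove the prediction on the Hodge type, in all genera and all dimensions, for varieties whose cohomology is generated under algebraic correspondences by cohomology groups of Hodge level at most three. We also prove it for complete intersections in such varieties, and for an arbitrary target when the insertions are generated in this way. Some cases of the conjecture itself follow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

The Gromov--Witten theory of a smooth projective variety $X$ produces linear maps
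\[
\Omega^X_{g,n,\beta}:H^*(X,\Q)^{\otimes n}\rightarrow H^*(\bM_{g,n},\Q),
\]
whose values are called Gromov--Witten classes. The cohomology of $\bM_{g,n}$ is mostly unknown. Nevertheless, Levine--Pandharipande \cite{LP} proposed that Gromov--Witten classes always lie in its tautological subring. This holds for toric varieties and homogeneous spaces by localization \cite{GP99}, and for targets with semisimple quantum cohomology by Teleman's classification \cite{Te}. It was proved for curves by Janda \cite{Ja}, and for complete intersections in projective space by Arg\"uz--Bousseau--Pandharipande--Zvonkine \cite{ABPZ}. Maulik--Ranganathan \cite{MR} obtained further cases from logarithmic degenerations.

Tautological classes are algebraic, so the conjecture predicts the following.
\begin{equation}\tag{H}\label{eqn:H}
\text{Every Gromov--Witten class is a Hodge class.}
\end{equation}
Equivalently, a Gromov--Witten class with insertions of types $(p_i,q_i)$ should vanish unless $\sum p_i=\sum q_i$. For numerical invariants this vanishing is automatic. For classes it is not, since $\bM_{g,n}$ has cohomology of other types, beginning with $H^{11,0}(\bM_{1,11})$. It does not follow from the axioms either: Pandharipande--Zvonkine \cite{PZ} constructed cohomological field theories whose values include that holomorphic form.

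In \cite{Ja} and \cite{ABPZ}, following \cite{OP}, transcendental insertions are controlled by the monodromy of a family of deformations of $X$. One therefore has to know the deformations, and nothing is obtained when $X$ is rigid. In this paper we replace geometric monodromy by an arithmetic argument, which uses only the cohomology of the target.

\subsection{The Hodge type of Gromov--Witten classes}

The \emph{level} of $H^j(Y)$ is the largest value of $|p-q|$ with $p+q=j$ and $h^{p,q}(Y)\neq0$. Let $H^*_\low(X)$ be the span of all classes which are obtained, by algebraic correspondences, from tensor products of cohomology groups of level at most three (Definition \ref{def:low}). This is a subalgebra of $H^*(X,\Q)$. It contains all algebraic classes and all classes of degree at most three. Our main results, Theorems \ref{thm:insertions} and \ref{thm:targets}, say in particular the following.
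\begin{quote}
For every $X$, every genus and every curve class, Gromov--Witten classes with insertions in $H^*_\low(X)$ are Hodge classes. If $H^*_\low(X)=H^*(X,\Q)$, then \eqref{eqn:H} holds for $X$, for its deformations, and for all smooth complete intersections of very ample divisors in $X$.
\end{quote}
For instance, \eqref{eqn:H} holds in any dimension as soon as $h^{p,q}(X)=0$ for $|p-q|\geq4$. It also holds for every variety whose motive is of abelian type, and for the Hilbert schemes of points of every surface. In these last two examples the level of $H^*(X)$ is unbounded. The proof applies equally to relative Gromov--Witten classes.

We do not prove the Levine--Pandharipande conjecture in general. We obtain it, under the above hypotheses, only in the ranges listed in Corollary \ref{cor:taut}. We also leave \eqref{eqn:H} open for arbitrary insertions on an arbitrary target. Remark \ref{rmk:limit} explains where the method stops.

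\subsection{Representations of conductor one}

The stack $\bM_{g,n}$ is smooth and proper over $\Z$, so its $\ell$-adic cohomology is unramified away from $\ell$ and crystalline at $\ell$. Such Galois representations are said to have conductor one. This property underlies the point counting results of van den Bogaart--Edixhoven \cite{BE}. Together with the classification of Chenevier--Lannes \cite{CL}, it also led to predictions on cohomology of small degree which were confirmed in \cite{BFP} and \cite{CLP}.

By work of Fontaine \cite{Fo} and Abrashkin \cite{Ab}, a smooth proper scheme over $\Z$ has only classes of type $(p,p)$ in degrees at most three. Their results do not apply to our problem directly. The target $X$ need not be defined over $\Q$, and it may have bad reduction. Moreover, $n$ insertions of level three can a priori produce a class of level $3n$.

Theorem \ref{thm:factor} removes these difficulties. It starts with an irreducible representation of conductor one and of dimension greater than one which occurs in a tensor construction on $V$. It produces another such representation $A$ for which $\End(A)$ occurs already in $\End(V)$. The Hodge--Tate weights of $A$ are then no further apart than those of $V$, and Fontaine's theorem applies to $A$.

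The proof requires lifting a projective representation. The method for this is due to Tate \cite{Se} and Wintenberger \cite{Wi}. It is developed systematically by Patrikis \cite{Pa}, and is used in conductor one by Ta\"ibi \cite{Ta}. We claim no novelty for the lifting, but include a proof of the case that we need.

\section{Gromov--Witten classes and Galois representations}

This section fixes notation and states the results that we take from the literature.

\subsection{Gromov--Witten classes}

Varieties are smooth and projective over $\C$ unless another base is specified. Singular cohomology and Chow groups have rational coefficients. A \emph{Hodge class} is a sum of rational classes of types $(p,p)$, where $p$ may vary. We always assume that $2g-2+n>0$.

Let $\beta\in H_2(X,\Z)$. The moduli space of stable maps has evaluation maps $\ev_i$ to $X$, a forgetful map $\pi$ to $\bM_{g,n}$, and a virtual class in its Chow group \cite{Be}.

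\begin{defn}
The \emph{Gromov--Witten class} with insertions $\gamma_1,\ldots,\gamma_n\in H^*(X)$ is
\[
\Omega^X_{g,n,\beta}(\gamma_1,\ldots,\gamma_n)=\pi_*\Big(\prod_{i=1}^n\ev_i^*\gamma_i\cap[\bM_{g,n}(X,\beta)]^{\vir}\Big)\in H^*(\bM_{g,n}).
\]
\end{defn}

Our main theorems use two properties of these classes. First, $\Omega^X_{g,n,\beta}$ is induced by an algebraic cycle on $X^n\times\bM_{g,n}$, namely the pushforward of the virtual class. Second, it is invariant under deformation of $X$ in a connected smooth projective family.

\subsection{Galois representations}

\begin{conv}
We fix $\ell=7$. The letter $k$ denotes a finitely generated subfield of $\C$, with algebraic closure $\bar k\subset\C$ and Galois group $G_k=\Gal(\bar k/k)$. Representations are continuous and finite dimensional, with coefficients in $\Ql$ unless stated otherwise. The cyclotomic character $\chi$ has Hodge--Tate weight $1$.
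\end{conv}

For $k\subset k'$, the map $G_{k'}\rightarrow G_k$ has open image. We use this map to regard representations of $G_k$ as representations of $G_{k'}$. In particular, representations of $G_\Q$ are representations of every $G_k$.

Every representation is defined over a finite extension $E$ of $\Q_\ell$. Terms from $\ell$-adic Hodge theory refer to the underlying $\Q_\ell$-representation of such a model. Crystalline representations are stable under sums, tensor products, duals, subquotients and unramified twists. A crystalline representation whose Hodge--Tate weights are all zero is unramified.

The \emph{monodromy group} of a representation $V$ is the Zariski closure of the image of the Galois group. Let $\langle V\rangle$ be the category of subquotients of finite sums of the representations $V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. It is the category of algebraic representations of the monodromy group.

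We use Faltings' comparison theorems \cite{Fa} in two forms.
\begin{enumerate}
\item The $\ell$-adic cohomology of the generic fiber of a smooth projective $\Z_{(\ell)}$-scheme is crystalline at $\ell$.
\item For a smooth projective variety $Y$ over a number field, the $\ell$-adic cohomology is de Rham at the places above $\ell$. Its filtered module is the de Rham cohomology of $Y$, compatibly with K\"unneth decompositions and algebraic correspondences. In particular, the Hodge--Tate weights of $H^j(Y)$ are the integers $-p$ with $h^{p,j-p}(Y)\neq0$.
\end{enumerate}

\begin{defn}
A representation of $G_\Q$ has \emph{conductor one} if it is crystalline at $\ell$ and unramified at every other prime.
\end{defn}

If $U$ has conductor one, then so does every object of $\langle U\rangle$.

\begin{lem}\label{lem:connected}
Let $U$ have conductor one.
\begin{enumerate}
\item The monodromy group of $U$ is connected, and it does not change when $G_\Q$ is replaced by $G_k$. If $U$ is irreducible, it is therefore irreducible under every $G_k$.
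\item If $\dim U=1$, then $U$ is a power of $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
By Minkowski's theorem, a representation of $G_\Q$ which is unramified at all primes is trivial.

Let $G$ be the monodromy group. The regular representation of $\pi_0(G)$ lies in $\langle U\rangle$, so it has conductor one. It has finite image, so its weights are zero. Hence it is unramified at $\ell$ as well, and $\pi_0(G)$ is trivial. The image of an open subgroup of $G_\Q$ is dense in a closed subgroup of finite index of $G$, which must be $G$. This proves (1).

In (2), $U$ has a single Hodge--Tate weight. After a twist by a power of $\chi$, it is unramified at all primes.
\end{proof}

The following theorem is the reason for the choice of $\ell$.

\begin{thm}[Fontaine \cite{Fo}]\label{thm:fontaine}
Let $V$ be a $\Q_7$-representation of $G_\Q$ which is unramified outside $7$, and crystalline at $7$ with Hodge--Tate weights in $[0,3]$. Then $V$ has a $G_\Q$-stable filtration such that $G_\Q$ acts on each graded piece through a power of $\chi$.
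\end{thm}

\begin{cor}\label{cor:fontaine}
Let $A$ be irreducible of conductor one. If the Hodge--Tate weights of $\End(A)$ lie in $[-3,3]$, then $\dim A=1$.
\end{cor}

\begin{proof}
The weights of $\End(A)$ are the differences of the weights of $A$. After a twist, we may therefore assume that the weights of $A$ lie in $[0,3]$. Apply Theorem \ref{thm:fontaine} to a model of $A$ over a finite extension of $\Q_7$. We find a nonzero vector on which $G_\Q$ acts by a power of $\chi$, and this vector spans $A$.
\end{proof}

\subsection{The moduli space of curves over the integers}

For every prime $q$, there is a smooth projective $\Z_{(q)}$-scheme with a finite surjective morphism to $\bM_{g,n}\otimes\Z_{(q)}$. Such covers are provided by non-abelian level structures, see Pikaart--de Jong \cite{PJ} and Boggi--Pikaart \cite{BP}. They give the following known fact. For general smooth proper stacks, see also \cite{BE} and \cite{KP}.

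\begin{prop}\label{prop:moduli}
The representation $H^a(\bM_{g,n},\Ql)$ of $G_\Q$ has conductor one and is pure of weight $a$.
\end{prop}

\begin{proof}
For each $q$, it embeds in the cohomology of the generic fiber of the above cover. Apply smooth proper base change if $q\neq\ell$, and the crystalline comparison theorem if $q=\ell$. Purity follows from \cite{De}.
\end{proof}

\section{The Hodge type of Gromov--Witten classes in all genera}

\subsection{Insertions of low level}

\begin{defn}\label{def:low}
Let $H^*_\low(X)\subset H^*(X)$ be the span of the images of all maps
\[
Z_*:H^{j_1}(Y_1)\otimes\cdots\otimes H^{j_s}(Y_s)\rightarrow H^*(X),
\]
where each $H^{j_i}(Y_i)$ has level at most three and $Z$ is an algebraic cycle on $Y_1\times\cdots\times Y_s\times X$.
\end{defn}

The space $H^*_\low(X)$ is a Hodge substructure. It is closed under cup products, because the cup product is itself an algebraic correspondence. Taking $Y_1$ to be a point shows that it contains the algebraic classes. Taking $Y_1=X$ shows that it contains every $H^j(X)$ of level at most three.

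\begin{thm}\label{thm:insertions}
Let $X$ be any smooth projective variety, and let $\gamma_1,\ldots,\gamma_n\in H^*_\low(X)$. Then $\Omega^X_{g,n,\beta}(\gamma_1,\ldots,\gamma_n)$ is a Hodge class for all $g$ and $\beta$.
\end{thm}

\begin{ex}
The equality $H^*_\low(X)=H^*(X)$ holds in each of the following cases.
\begin{enumerate}
\item $h^{p,q}(X)=0$ whenever $|p-q|\geq4$.
\item The ring $H^*(X)$ is generated by algebraic classes and classes of degree at most three.
\item The homological motive of $X$ is a summand of a sum of Tate twists of motives of products, where each factor is an abelian variety or has dimension at most three. This includes all varieties with motive of abelian type. By \cite{dCM}, it includes the Hilbert schemes of points of any surface.
\end{enumerate}
\end{ex}

\subsection{Arbitrary insertions}

Suppose that $X\subset\Pp^N$ is defined over $k$ and that $\dim X\geq2$. We call a hyperplane section \emph{generic} if the coefficients of its equation are algebraically independent over $k$.

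\begin{defn}
Let $\cS$ be the smallest class of smooth projective varieties which contains every $X$ with $H^*_\low(X)=H^*(X)$ and is closed under
\begin{enumerate}
\item products, and projectivizations of vector bundles;
\item blowing up along a smooth center which belongs to $\cS$;
\item passing to a smooth projective image under a surjective morphism;
\item generic hyperplane sections.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:targets}
Let $X$ be deformation equivalent to a member of $\cS$. For example, $X$ may be any smooth complete intersection of very ample divisors, of positive dimension, in a member of $\cS$. Then all Gromov--Witten classes of $X$ are Hodge classes. Equivalently, for $\gamma_i\in H^{p_i,q_i}(X)$,
\[
\Omega^X_{g,n,\beta}(\gamma_1,\ldots,\gamma_n)=0\quad\text{unless}\quad\sum_i p_i=\sum_i q_i.
\]
\end{thm}

The two formulations agree because $\Omega^X_{g,n,\beta}$ is a morphism of Hodge structures up to a Tate twist. Both theorems are proved in Section \ref{sec:proofs}.

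\subsection{Negligible representations}

\begin{defn}
A representation $V$ of $G_k$ is \emph{negligible} if the following holds for every finite extension $k'/k$. Any irreducible representation of conductor one which, as a representation of $G_{k'}$, lies in $\langle V|_{G_{k'}}\rangle$ has dimension one.
\end{defn}

The property does not change if $k$ is replaced by a larger finitely generated field. Hence it makes sense to call $H^j(Y)$ negligible for a complex variety $Y$: we choose a model over some $k$ and take its $\ell$-adic cohomology.

If $V$ is negligible, so is every object of $\langle V\rangle$. If an open subgroup of $G_k$ acts on $V$ through an abelian group, then $V$ is negligible by Lemma \ref{lem:connected}(1). In particular $\chi$ is negligible. Three further facts are proved in Section \ref{sec:factor}, which does not use the rest of the present section.
\begin{itemize}
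\item Sums and tensor products of negligible representations are negligible (Corollary \ref{cor:tensor}).
\item A cohomology group of level at most three is negligible (Corollary \ref{cor:level}).
\item The vanishing cohomology of a generic hyperplane section is negligible (Corollary \ref{cor:vanishing}).
\end{itemize}

\begin{thm}\label{thm:corr}
Suppose that $H^{j_1}(Y_1),\ldots,H^{j_s}(Y_s)$ are negligible. For any algebraic cycle $Z$ on $Y_1\times\cdots\times Y_s\times\bM_{g,n}$, the image of
\[
Z_*:H^{j_1}(Y_1)\otimes\cdots\otimes H^{j_s}(Y_s)\rightarrow H^*(\bM_{g,n})
\]
consists of Hodge classes.
\end{thm}

\begin{proof}
We may assume that $Z$ has pure dimension. The image is then a Hodge substructure $I$ of a single group $H^a(\bM_{g,n})$. We assume that $I\neq0$, and we choose $k$ over which $Z$ and the $Y_i$ are defined.

We first determine the composition factors of $I_\ell=I\otimes\Ql$. This space is stable under $G_k$, and it is a quotient of a Tate twist of $\bigotimes_iH^{j_i}(Y_i,\Ql)$. By Corollary \ref{cor:tensor}, it is negligible.

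Choose a composition series of $H^a(\bM_{g,n},\Ql)$ under $G_\Q$. Its factors have conductor one by Proposition \ref{prop:moduli}, and they stay irreducible under $G_k$ by Lemma \ref{lem:connected}(1). By the Jordan--H\"older theorem, each composition factor of $I_\ell$ is the restriction of one of them, say $U$. Since $I_\ell$ is negligible, $\dim U=1$. By Lemma \ref{lem:connected}(2) and purity, $a$ is even and $U=\chi^{-a/2}$. We have shown:
\begin{equation}\label{eqn:factors}
\begin{gathered}
\text{an open subgroup of $G_\Q$ preserves $I_\ell$,}\\
\text{and all its composition factors on $I_\ell$ equal $\chi^{-a/2}$.}
\end{gathered}
\end{equation}

To pass from \eqref{eqn:factors} to the Hodge structure, we realize $I$ over a number field. Choose a smooth projective $\Q$-scheme $M$ with a finite surjective morphism to $\bM_{g,n}$. We regard $I$ as a subspace of $H^a(M)$, and we replace $Z$ by its pullback to $Y_1\times\cdots\times Y_s\times M$.

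Spread out the $Y_i$ to smooth projective families over a smooth integral $\Q$-scheme $T$ of finite type with function field $k$, and spread out $Z$ as well. The inclusion $k\subset\C$ is a point of $T(\C)$. The map $Z_*$ extends to a morphism from a local system on $T(\C)$ to the constant local system $H^a(M)$. Its image is therefore the same subspace $I$ at every point of the connected component of our point. This component contains a point defined over a number field $F\subset\C$.

Thus $I$ is the image of a K\"unneth component under a correspondence defined over $F$. The de Rham comparison theorem shows that the Hodge--Tate weights of $I_\ell$ are exactly the integers $-p$ for which $I^{p,a-p}\neq0$. By \eqref{eqn:factors}, the only weight is $-a/2$. Hence $I$ has type $(a/2,a/2)$.
\end{proof}

\subsection{Proofs of the two theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:insertions}]
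By multilinearity, we may assume that each $\gamma_i$ lies in the image of one map as in Definition \ref{def:low}. Compose the exterior product of these $n$ correspondences with the correspondence which induces $\Omega^X_{g,n,\beta}$. The source of the composition is a tensor product of cohomology groups of level at most three. These are negligible by Corollary \ref{cor:level}, so Theorem \ref{thm:corr} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:targets}]
We claim that every member of $\cS$ has negligible cohomology. We use Corollary \ref{cor:tensor} throughout.

If $H^*_\low(X)=H^*(X)$, then $H^*(X)$ is a quotient of a finite sum of Tate twists of tensor products of groups of level at most three. The quotient map is Galois equivariant over a field of definition of the cycles involved. Hence $H^*(X)$ is negligible by Corollary \ref{cor:level}.

Operations (1) and (2) preserve negligibility by the K\"unneth, projective bundle and blow-up formulas. Operation (3) does so because pullback along a surjective morphism is injective. For (4), let $Y\subset X$ be a generic hyperplane section of dimension $m$. The Lefschetz theorems give
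\[
H^j(Y)\cong H^j(X)\quad(j<m),\qquad H^m(Y)\cong H^m(X)\oplus H^m_\van(Y),
\]
and the groups of degree greater than $m$ are determined by Poincar\'e duality. Corollary \ref{cor:vanishing} completes the proof of the claim.

For $X\in\cS$, we now apply Theorem \ref{thm:corr} with $Y_1=\cdots=Y_n=X$. Deformation invariance extends the conclusion to the deformation class of $X$.

Finally, let $L_1,\ldots,L_c$ be very ample line bundles on a member of $\cS$. The tuples of sections with smooth zero scheme of codimension $c$ form a Zariski open subset of a vector space, which is connected. It contains a tuple whose coefficients are algebraically independent over a field of definition. The zero scheme of this tuple is an iterated generic hyperplane section, so it belongs to $\cS$.
\end{proof}

\section{Tensor factors of conductor one}\label{sec:factor}

We begin with the statement on which Section 3 depends, and derive from it the three corollaries used there.

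\begin{thm}\label{thm:factor}
Let $V_1,\ldots,V_s$ be representations of $G_k$ whose direct sum is not negligible. Then there exist an index $i$, a finite extension $k'/k$, and an irreducible representation $A$ of conductor one with $\dim A>1$, such that $\End(A)$ is a subquotient of $\End(V_i)$ as a representation of $G_{k'}$.
\end{thm}

\begin{cor}\label{cor:tensor}
Finite sums and tensor products of negligible representations are negligible.
\end{cor}

\begin{proof}
A tensor product lies in the category generated by the sum, so it suffices to treat sums. Suppose that the $V_i$ are negligible and their sum is not. Take $i$ and $A$ as in Theorem \ref{thm:factor}. The monodromy group of $A$ is connected and reductive, and it is not a torus. A simple ideal of its Lie algebra is an irreducible subrepresentation of $\End(A)$ of dimension greater than one. This representation has conductor one and lies in $\langle V_i|_{G_{k'}}\rangle$, a contradiction.
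\end{proof}

\begin{cor}\label{cor:level}
If $H^j(Y)$ has level at most three, then it is negligible.
\end{cor}

\begin{proof}
Suppose not, and put $V=H^j(Y,\Ql)$. After enlarging $k$, Theorem \ref{thm:factor} gives an irreducible $A$ of conductor one, with $\dim A>1$, such that $\End(A)$ is a subquotient of $\End(V)$.

Spread out $Y$ to a smooth projective family over a smooth integral $\Q$-scheme $T$ of finite type with function field $k$. The actions of $G_k$ on $V$ and on $A$ factor through the surjection $G_k\rightarrow\pi_1(T)$. So $\End(A)$ is a subquotient of $\End(V)$ as a representation of $\pi_1(T)$. Restrict to a closed point $t\in T$, with residue field $F$. We find that $\End(A)|_{G_F}$ is a subquotient of $\End(H^j(Y_{\bar t},\Ql))$.

The variety $Y_t$ has the same Hodge numbers as $Y$. Hence any two Hodge--Tate weights of $H^j(Y_{\bar t},\Ql)$ differ by at most three. It follows that the weights of $\End(A)$ lie in $[-3,3]$, which contradicts Corollary \ref{cor:fontaine}.
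\end{proof}

For the last corollary we recall Deligne's theorem on hyperplane sections \cite[Section 4.4]{De}. If the vanishing cohomology is nonzero, geometric monodromy acts on it absolutely irreducibly. The Zariski closure of the image is either finite, or the full symplectic or orthogonal group of the intersection form.

\begin{cor}\label{cor:vanishing}
The vanishing cohomology of a generic hyperplane section is negligible.
\end{cor}

\begin{proof}
Let $X\subset\Pp^N$ be defined over $k_0$, and let $k$ be obtained by adjoining the coefficients of the hyperplane. Let $V$ be the vanishing cohomology, which we may assume to be nonzero. The normal subgroup $\Gamma=\Gal(\bar k/\bar k_0k)$ of $G_k$ acts on $V$ by geometric monodromy, and maps trivially to $G_\Q$.

Suppose that $\Gamma$ has finite image. An open subgroup of $G_k$ centralizes this image, and so acts by scalars by Schur's lemma. Suppose next that the form is symmetric and $\dim V\leq2$. Then $G_k$ acts through a group of orthogonal similitudes whose identity component is a torus. In both cases an open subgroup acts through an abelian group, so $V$ is negligible.

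In the remaining cases, every open subgroup of $\Gamma$ acts irreducibly on $V$. It therefore acts semisimply on $\End(V)$, with exactly one trivial constituent. On the other hand, $\Gamma$ acts trivially on $\End(A)$ for any representation $A$ of $G_\Q$. The conclusion of Theorem \ref{thm:factor} is thus impossible.
\end{proof}

\subsection{Finding a projective representation}

Theorem \ref{thm:factor} follows at once from the next two lemmas.

\begin{lem}\label{lem:projective}
Under the hypothesis of Theorem \ref{thm:factor}, there exist an index $i$, a finite extension $k'/k$, an integer $d>1$ and a continuous homomorphism
\[
\bar\rho:G_\Q\rightarrow\PGL_d(\Ql)
\]
with the following properties. It preserves no proper nonzero subspace. Its conjugation representation on the matrix algebra $M_d(\Ql)$ has conductor one, and is a subquotient of $\End(V_i)$ under $G_{k'}$.
\end{lem}

\begin{lem}\label{lem:lift}
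Let $\bar\rho:G_\Q\rightarrow\PGL_d(\Ql)$ be a continuous homomorphism whose conjugation representation on $M_d(\Ql)$ has conductor one. Then $\bar\rho$ lifts to a representation of conductor one.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:projective}]
Put $V=\bigoplus_iV_i$. After a finite extension of $k$, there is an irreducible $U$ of conductor one, with $\dim U>1$, which lies in $\langle V\rangle$. After a further finite extension, the monodromy group $\widetilde H$ of $V$ is connected.

Let $H$ be the quotient of $\widetilde H$ by its unipotent radical. The composition factors of the $V_i$ are irreducible representations of $H$. Their sum is faithful, because its kernel in $\widetilde H$ is normal and unipotent.

Let $G$ be the monodromy group of $U$ as a representation of $G_\Q$. By Lemma \ref{lem:connected}(1), $U$ is an irreducible representation of $\widetilde H$ with image $G$. This gives a surjection $H\rightarrow G$ which is compatible with $G_k\rightarrow G_\Q$. The connected reductive group $G$ is not a torus, since $\dim U>1$. We may therefore choose a surjection from $G$ onto a simple group $S$ of adjoint type. Write
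\[
\operatorname{Lie}(H)=\mathfrak s\oplus\mathfrak k,
\]
where $\mathfrak k$ is the kernel of the map to $\operatorname{Lie}(S)$, and $\mathfrak s\cong\operatorname{Lie}(S)$ is the complementary ideal.

By faithfulness, $\mathfrak s$ acts nontrivially on some composition factor $W$ of some $V_i$. As $W$ is an irreducible module over $\mathfrak s\oplus\mathfrak k$, we have
\[
W=A_0\otimes B,
\]
where $A_0$ is an irreducible $\mathfrak s$-module of dimension $d>1$, and $B$ is an irreducible $\mathfrak k$-module. The module $A_0$ integrates to the simply connected cover of $S$, whose center acts by scalars. We obtain a homomorphism $S\rightarrow\PGL(A_0)$, and we define $\bar\rho$ to be the composition
\[
G_\Q\rightarrow G\rightarrow S\rightarrow\PGL(A_0).
\]

The image of $G_\Q$ is Zariski dense in $S$, so $\bar\rho$ preserves no proper nonzero subspace. The representation $\End(A_0)$ is an algebraic representation of $G$. It thus lies in $\langle U\rangle$ and has conductor one. Finally, the inclusion
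\[
\End(A_0)\rightarrow\End(W),\qquad f\mapsto f\otimes1,
\]
commutes with $\operatorname{Lie}(H)$. Since $H$ is connected, it commutes with $H$, and hence with $G_k$. As $\End(W)$ is a subquotient of $\End(V_i)$, the lemma follows.
\end{proof}

\subsection{Lifting without ramification}

We now prove Lemma \ref{lem:lift}. Choose a finite extension $E/\Q_\ell$ such that $\bar\rho$ takes values in $\PGL_d(E)$. We enlarge $E$ finitely many times below.

\subsubsection*{Step 1, a crystalline lift at $\ell$.}

The representation $M_d$ of $\PGL_d$ is faithful. Hence $R\circ\bar\rho$ is crystalline at $\ell$ for every algebraic representation $R$ of $\PGL_d$ over $E$. The functor
\[
R\mapsto D_\cris(R\circ\bar\rho|_{G_{\Q_\ell}})
\]
is a fiber functor with values in $E$-vector spaces. It carries an exact tensor filtration and a tensor automorphism $\varphi$. The latter is linear because the ground field is $\Q_\ell$.

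After enlarging $E$, we identify this functor with the forgetful functor. Then $\varphi$ is an element of $\PGL_d(E)$, and the filtration is split by a cocharacter of $\PGL_d$ \cite[Chapter IV, Section 2]{Sa}. Lift the cocharacter to $\GL_d$, and lift $\varphi$ to a matrix $\Phi\in\GL_d(E)$. These lifts make $D=E^d$ a filtered $\varphi$-module, with an isomorphism
\begin{equation}\label{eqn:end}
\End(D)\cong D_\cris(M_d(E))
\end{equation}
of algebras in the category of filtered $\varphi$-modules.

For a filtered $\varphi$-module $N$ over $E$, let $\delta(N)$ be the sum of the jumps of the filtration, counted with multiplicity, minus the $\ell$-adic valuation of $\det\varphi$. Recall that $N$ is weakly admissible if $\delta(N)=0$ and $\delta(N')\leq0$ for every $\varphi$-stable $E$-subspace $N'$ with the induced filtration. By Colmez--Fontaine \cite{CF}, $D_\cris$ is a tensor equivalence from crystalline representations to weakly admissible modules. See \cite[Section 3.1.1]{BM} for the formulation with coefficients.

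After enlarging $E$, we rescale $\Phi$ so that $\delta(D)=0$. This does not affect \eqref{eqn:end}. If $D'\subset D$ is stable under $\Phi$, then $D'\otimes D^\vee$ is a subobject of the weakly admissible module $\End(D)$. Therefore
\[
d\,\delta(D')=d\,\delta(D')-(\dim D')\,\delta(D)=\delta(D'\otimes D^\vee)\leq0.
\]
So $D$ is weakly admissible, and $D=D_\cris(A_\ell)$ for a crystalline representation $A_\ell$ of $G_{\Q_\ell}$. Now \eqref{eqn:end} gives a Galois equivariant isomorphism of algebras $\End(A_\ell)\cong M_d(E)$. By the Skolem--Noether theorem, $A_\ell$ is a lift of $\bar\rho|_{G_{\Q_\ell}}$.

\subsubsection*{Step 2, a global lift.}

The group $E^*/(E^*)^d$ is finite. After enlarging $E$, we may thus assume that $E$ contains the group $\mu_d$ of $d$th roots of unity, and that $\bar\rho(G_\Q)$ lies in the image of $\SL_d(E)$. The obstruction to lifting $\bar\rho$ continuously to $\SL_d(E)$ is a class in $H^2(G_\Q,\mu_d)$, where $G_\Q$ acts trivially on the coefficients.

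Tate's theorem \cite[Section 6]{Se} states that $H^2(G_\Q,\Q/\Z)=0$ for the trivial action. Hence the obstruction vanishes in $H^2(G_\Q,\mu_m)$ for some multiple $m$ of $d$. After adjoining $\mu_m$ to $E$, we obtain a continuous lift
\[
\rho:G_\Q\rightarrow\mu_m\cdot\SL_d(E).
\]

For a prime $q\neq\ell$, the homomorphism $\bar\rho$ is trivial on the inertia group $I_q$, so $\rho(I_q)\subset\mu_m$. Choose an open normal subgroup of $G_\Q$ whose image under $\rho$ meets $\mu_m$ trivially. It contains $I_q$ for all but finitely many $q$. Hence $\rho$ is ramified at only finitely many primes.

\subsubsection*{Step 3, a twist.}

For $q\neq\ell$, the group $\rho(G_{\Q_q})$ is topologically generated by scalars and the image of a Frobenius element, so it is abelian. The character $\rho|_{I_q}$ therefore factors through the inertia subgroup $\Z_q^*$ of $G_{\Q_q}^{\mathrm{ab}}$. Call the resulting character $\varepsilon_q$. It is trivial for almost all $q$.

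At $\ell$, the representations $\rho|_{G_{\Q_\ell}}$ and $A_\ell$ lift the same projective representation. So the first is the twist of the second by a continuous character. Let $\varepsilon_\ell$ be the restriction of this character to $\Z_\ell^*$.

By the Kronecker--Weber theorem, $G_\Q^{\mathrm{ab}}$ is the product of its inertia subgroups $\Z_q^*$ over all primes $q$. Hence $\varepsilon=\prod_q\varepsilon_q$ is a continuous character of $G_\Q$. The lift $\rho\otimes\varepsilon^{-1}$ of $\bar\rho$ is unramified away from $\ell$. At $\ell$ it is an unramified twist of $A_\ell$, and so it is crystalline. This proves Lemma \ref{lem:lift}, and with it Theorem \ref{thm:factor}. \qed

\begin{rmk}\label{rmk:limit}
The number three enters only through Corollary \ref{cor:fontaine}. If that corollary were known for some prime $\ell$ with $[-w,w]$ in place of $[-3,3]$, the same proofs would give all our results for level at most $w$. The automorphic classification in \cite{CL} suggests $w=10$, but this is conjectural.

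The argument cannot reach $w=11$, because of the representation attached to the cusp form of weight $12$. This representation occurs in $H^{11}(\bM_{1,11})$, and Theorem \ref{thm:corr} fails without a hypothesis on the $Y_i$. A proof of \eqref{eqn:H} for all targets must therefore use more about the virtual class than its algebraicity.
\end{rmk}

\section{Consequences for tautological classes and relative theory}

Hodge classes have even degree. Our theorems therefore give the Levine--Pandharipande conjecture wherever the even cohomology of $\bM_{g,n}$ is known to be tautological. Petersen proved this for $\bM_{1,n}$ with $n$ arbitrary \cite{Pe14}, and for $\bM_{2,n}$ with $n<20$ \cite{Pe16}. Canning--Larson--Payne \cite{CLP} proved that the homology group $H_a(\bM_{g,n})$ is tautological for all $g,n$ and all even $a\leq14$.

\begin{cor}\label{cor:taut}
Suppose that the insertions lie in $H^*_\low(X)$, or that $X$ is as in Theorem \ref{thm:targets}. Then $\Omega^X_{g,n,\beta}(\gamma_1,\ldots,\gamma_n)$ is tautological in each of the following cases:
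\begin{enumerate}
\item $g=1$;
\item $g=2$ and $n<20$;
\item $g$ and $n$ are arbitrary, and the class has homological degree at most $15$.
\end{enumerate}
\end{cor}

\begin{rmk}
Graber--Pandharipande \cite{GP03} showed that certain algebraic classes are not tautological by finding odd K\"unneth components in their restrictions to a product of moduli spaces in the boundary. Let $X$ be as in Theorem \ref{thm:targets}. By the splitting axioms, the pullback of a Gromov--Witten class of $X$ under any gluing map is a sum of exterior products of Hodge classes. Hence that criterion cannot produce a counterexample to the conjecture from such a target, in any genus.
\end{rmk}

Theorem \ref{thm:corr} applies to any curve counting theory which is defined by algebraic cycles. We state the result for a smooth divisor $D\subset X$. Let $\Gamma$ specify a genus $g$, a curve class $\beta$, $n$ interior markings, and $r$ relative markings with nonzero contact orders. Assume that $2g-2+n+r>0$. There is a relative Gromov--Witten cycle
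\[
\mathfrak c_\Gamma(X/D)\in A_*\big(\bM_{g,n+r}(X,\beta)\times_{X^r}D^r\big).
\]
For positive contact orders it is the pushforward of J.~Li's virtual class \cite{Li}. For contact orders of either sign it was defined by Fan--Wu--You \cite{FWY}. Its pushforward to $X^n\times D^r\times\bM_{g,n+r}$ induces the relative Gromov--Witten classes
\[
\Omega^{(X,D)}_\Gamma:H^*(X)^{\otimes n}\otimes H^*(D)^{\otimes r}\rightarrow H^*(\bM_{g,n+r}).
\]

\begin{cor}
For every $\Gamma$, the map $\Omega^{(X,D)}_\Gamma$ sends $H^*_\low(X)^{\otimes n}\otimes H^*_\low(D)^{\otimes r}$ to Hodge classes. If $X$ and $D$ belong to $\cS$, its whole image consists of Hodge classes.
\end{cor}

\begin{proof}
The first statement follows by composing correspondences, as in the proof of Theorem \ref{thm:insertions}. For the second, the proof of Theorem \ref{thm:targets} shows that $H^*(X)$ and $H^*(D)$ are negligible, so Theorem \ref{thm:corr} applies.
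\end{proof}

\end{document}
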